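\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Cx{\mathbb{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}
\newcommand\cU{\mathcal{U}}
\renewcommand\H{\mathrm{H}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\ev{\mathrm{ev}}
\newcommand\id{\mathrm{id}}
\newcommand\ab{\mathrm{ab}}
\newcommand\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The section conjecture for curves with many moduli}
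\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Grothendieck's section conjecture for every smooth proper curve of genus $g\ge2$, over a finitely generated field of characteristic zero, whose moduli have transcendence degree at least $(5g-1)/2$. This includes the generic curve of genus $g\ge 5$ over every finitely generated extension of its field of definition. The result is deduced from a geometric analogue for families of complex curves, which also shows that the profinite Birman sequence does not virtually split for $g\ge5$. A splitting of the fundamental group gives a solution of a Maurer--Cartan equation with coefficients in Prym local systems. Weights make this solution algebraic, and a residue calculation extracts a rational point from it.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

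For a smooth proper geometrically connected curve $X$ of genus $g\ge2$ over a field $K$, the \'etale fundamental group sits in an exact sequence
$$
1\to\pi_1(X_{\bar K})\to\pi_1(X)\to\Gal(\bar K/K)\to1.
$$
Each rational point splits this sequence, uniquely up to conjugation by $\pi_1(X_{\bar K})$. Grothendieck's section conjecture (\cite{Gro}) asserts that when $K$ is finitely generated over $\Q$, this gives a bijection between $X(K)$ and conjugacy classes of splittings. Injectivity is known, so the problem is to construct a point from a splitting.

Write $\mu(X)$ for the transcendence degree over $\Q$ of the point of the moduli space $\cM_g$ defined by $X$. In this paper, we prove the conjecture whenever
$$
\mu(X)\ge\frac{5g-1}{2}
$$
(Theorem \ref{arith}). Equivalently, the closure of this point has codimension at most $(g-5)/2$. This covers the generic point of $\cM_g$ for $g\ge5$, the generic point of any divisor for $g\ge7$, and so on. The hypothesis is unaffected by enlarging $K$, so $X$ may have as many rational points as we please. Our methods say nothing about curves over number fields.

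The closest earlier result is due to Hain (\cite{Hain}), who used weighted completions of mapping class groups to prove the conjecture for the universal curve of genus $g\ge5$ over the function field of $\cM_{g,n}$, possibly with a level structure. There, the only points are the $n$ tautological ones. Further obstructions to splittings for the generic curve were found in \cite{LLSS}, and many curves are known to satisfy the conjecture because they have no splittings (see \cite{Stix}). The results of \cite{Saidi} and \cite{Bre} over finitely generated fields are conditional on the conjecture over number fields. As far as we know, the conjecture had not been proved for any curve over all finite extensions of its base field.

The arithmetic statement follows from a geometric one. If $X\to B$ is a family of curves over a smooth complex variety, with at least $(5g-1)/2$ moduli, then every splitting of $\pi_1(X)\to\pi_1(B)$ comes from a unique morphism $B\to X$ (Theorem \ref{geom}). Consequently, the profinite Birman sequence has no splitting over any open subgroup when $g\ge5$ (Corollary \ref{birman}). For discrete groups and $g\ge4$, this last statement is due to Chen and Salter (\cite{CS}).

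Our approach is based on the central idea of Pridham's theory of pro-algebraic homotopy types (\cite{Pri}). A non-nilpotent space is studied there through its completion relative to a reductive quotient of the fundamental group. Maps then become solutions of Maurer--Cartan equations with coefficients in semisimple local systems, and Hodge theory equips these equations with weights. We apply this to a splitting, taking for coefficients the first cohomology of finite covers of the fibres. Only the quadratic part of the equation is needed, and we derive that directly.

In Section \ref{sections}, we recall Tamagawa's reduction of the problem to finding points on certain finite covers of $X$. We then attach to a splitting its cycle class $\sigma$, as in \cite{Moc} and \cite{EW}, and write down the quadratic equation which $\sigma$ satisfies.

In Section \ref{twisted}, we choose the coefficients. They come from general torsion line bundles on a cover of the fibre, for which twisted differentials separate many points. The relevance of global generation to period maps of finite covers is a theme of \cite{LL}.

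In Section \ref{weights}, we show that the equation forces the corresponding components of $\sigma$ to have type $(1,1)$, although $\sigma$ is only an $\ell$-adic class. It thus has an infinitesimal invariant, in the sense of Griffiths, Green and Voisin, and the equation becomes an identity between quadratic differentials.

In Section \ref{solve}, we solve this identity. Contracting with a Schiffer variation gives a linear form on twisted differentials, and we prove that it is evaluation at a point. Schiffer variations were used to compute infinitesimal invariants in \cite{CP} and \cite{GG}; indeed, the main theorem of \cite{GG} says that $K_X/(2g-2)$ fails the Chow-theoretic version of our equation on the generic curve of genus at least $4$. The plan of recovering a point from a linear form on the differentials of covers goes back to Mochizuki (\cite{Moc}).

In Section \ref{conj}, we deduce the main theorems.

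\section{Splittings and cycle classes}\label{sections}

\subsection{Neighbourhoods}

All fundamental groups are \'etale. Let $S$ be a connected normal Noetherian scheme of characteristic zero, and $X\to S$ a smooth proper family of geometrically connected curves of genus $g\ge2$. There is an exact sequence
$$
1\to\Pi\to\pi_1(X)\to\pi_1(S)\to1,
$$
where $\Pi$ is the fundamental group of a geometric fibre.

\begin{definition}
A \emph{splitting} is a continuous homomorphic section $s\co\pi_1(S)\to\pi_1(X)$. A point $x\in X(S)$ \emph{induces} $s$ if the splitting defined by $x$ is $\Pi$-conjugate to $s$.

Given $s$ and an open characteristic subgroup $\Pi'\le\Pi$, the finite \'etale cover $X'\to X$ corresponding to $\Pi'\cdot s(\pi_1S)$ is called a \emph{neighbourhood} of $s$.
\end{definition}

The geometric fibres of $X'\to S$ are connected Galois covers of those of $X$, and $s$ is also a splitting for $X'$. Any point of $X(S)$ inducing $s$ lifts to a point of $X'(S)$ inducing $s$.

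\begin{lemma}[Tamagawa, \cite{Tam}]\label{limit}
If $X'(S)$ is finite and non-empty for a cofinal family of neighbourhoods $X'$ of $s$, then $s$ is induced by a point of $X(S)$.
\end{lemma}
\begin{proof}
The set $\varprojlim X'(S)$ is non-empty. An element of it is a point of the pro-\'etale cover corresponding to $s(\pi_1S)$. The splitting defined by its image in $X(S)$ is therefore conjugate to one with values in $s(\pi_1S)$, and the only such splitting is $s$.
\end{proof}

Until the end of Section \ref{solve}, we work in the following setting. The base is a smooth connected complex variety $B$, with function field $K$. The image of $B$ in $\cM_g$ has codimension $c$, and
\begin{equation}\label{bound}
g\ge2c+5.
\end{equation}
We fix a splitting $s$, and a neighbourhood $X'$ of degree $d\ge g$ over $X$. Our aim is to prove the following.

\begin{proposition}\label{main}
There is a point $x'\in X'(K)$ with the property that any point of $X'(B)$ inducing $s$ is equal to $x'$.
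\end{proposition}

A splitting over $B$ restricts to a splitting over any non-empty open subset, so we may shrink $B$. We therefore assume that $B$ is an Artin neighbourhood (\cite{SGA4} Expos\'e XI).

\subsection{The Maurer--Cartan equation}

Let $Y$ be any neighbourhood of $s$. Write $Y^n$ for its $n$th fibre power over $B$, with projections $p_i\co Y^n\to Y$, and $\Delta\subset Y^2$ for the diagonal.

\begin{lemma}\label{cycle}
There is a class $\sigma\in\H^2(Y,\Cx)$, of degree $1$ on the fibres, such that
\begin{equation}\label{mc}
p_1^*\sigma\cup p_2^*\sigma=[\Delta]\cup p_1^*\sigma\quad\in\H^4(Y^2,\Cx).
\end{equation}
If $y\in Y(B)$ induces $s$, then $\sigma$ is the class of the divisor $y(B)$.
\end{lemma}
\begin{proof}
Each $Y^n$ is an iterated fibration in curves of non-positive Euler characteristic. It is thus aspherical, with fundamental group good in the sense of Serre, so its $\ell$-adic cohomology is the continuous cohomology of $\pi_1(Y^n)$. This group is the $n$th fibre power of $\pi_1(Y)$ over $\pi_1(B)$.

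Define $\sigma$ to be the pullback of $[\Delta]$ along $(\id,s)\co\pi_1(Y)\to\pi_1(Y^2)$, and embed $\Q_\ell$ in $\Cx$. On a fibre, this homomorphism is $\gamma\mapsto(\gamma,1)$, so $\sigma$ restricts to the class of a point. If $s$ is induced by $y$, then $\sigma=(\id,y)^*[\Delta]=[y(B)]$.

On $Y^3$ we have $[\Delta_{13}]\cup[\Delta_{23}]=[\Delta_{12}]\cup[\Delta_{13}]$, both sides being the class of the small diagonal. Pulling back along $(\id,\id,s)$ gives (\ref{mc}).
\end{proof}

\begin{remark}
Let $\mathbb{H}$ be the local system on $B$ formed by $\H^1$ of the fibres of $Y$. Then $\sigma$ has a Leray component $\xi\in\H^1(B,\mathbb{H})$, and (\ref{mc}) expresses $\xi\cup\xi\in\H^2(B,\mathbb{H}\ten\mathbb{H})$ as an affine function of $\xi$. In the language of \cite{Pri}, $s$ splits the Malcev completions relative to the monodromy of $\mathbb{H}$, and this is the quadratic part of the Maurer--Cartan equation for that splitting.
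\end{remark}

\section{Twisted differentials}\label{twisted}

Write $C=X_{\bar K}$ and $C'=X'_{\bar K}$. The Galois cover $\pi\co C'\to C$ has degree $d$, so $C'$ has genus $g'=d(g-1)+1$. We use the same symbol for a divisor or bundle on $C$ and for its pullback to any \'etale cover. In particular, $\omega$ always denotes the canonical bundle.

\subsection{Good line bundles}

For $L\in\Pic^0(C')$, set $V_L=\pi_*L$ and
$$
E_L=\H^0(C',L\ten\omega)=\H^0(C,V_L\ten\omega).
$$
For an effective divisor $D$ on $C$ and a subspace $U\le E_L$, write $U(-D)$ for the space of sections in $U$ vanishing on $D$.

\begin{definition}
Say that $L$ is \emph{good} if $\H^0(C',L^{\pm1}(D))=0$ for all effective divisors $D$ on $C$ of degree at most $g-2$, and for general effective $D$ of degree $g-1$.

Say that a pair $(L,L')$ is \emph{compatible} if $L$, $L'$ and $L\ten\gamma^*L'$ are good for all $\gamma\in\Gal(C'/C)$.
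\end{definition}

A good line bundle is non-trivial, and its inverse is good. By Serre duality, if $L$ is good then
\begin{equation}\label{span}
E_L\to(V_L\ten\omega)|_D\quad\text{is surjective}
\end{equation}
for all $D$ of degree at most $g-2$, and for general $D$ of degree $g-1$.

\begin{lemma}\label{choose}
There are torsion line bundles $L_0,L_0'$ on $C'$ such that $(\tau L_0,L_0')$ is compatible for all $\tau\in\Gal(\bar K/K)$.
\end{lemma}
\begin{proof}
The line bundles $\cO(D'-\pi^*D)$, with $D$ effective of degree $g-2$ on $C$ and $D'$ effective of degree $d(g-2)$ on $C'$, form a closed set of dimension at most $(d+1)(g-2)$. This is less than $g'$, since $d\ge g$. For fixed $D$ of degree $g-1$, the condition $\H^0(L(D))\ne0$ defines a translate of the theta divisor. Good line bundles thus form a dense open subset of $\Pic^0(C')$, which is Galois-stable.

Torsion points are dense, so we may choose a good torsion $L_0$. Its Galois orbit is finite, so $L_0'$ only has to lie in a finite intersection of dense open sets.
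\end{proof}

Choose $n$ killing $L_0$ and $L_0'$. From now on, $Y$ is the neighbourhood given by the kernel of $\Pi'\to G:=(\Pi')^{\ab}/n$, and $C''=Y_{\bar K}$. The direct image of $\cO_{C''}$ on $C'$ is the sum of its $G$-eigensheaves, which are the $n$-torsion line bundles. We only consider these line bundles, regarding their sections as functions on $C''$, and we label the characters of $G$ by them.

The trace from $C''$ to $C$ identifies $V_{L^{-1}}$ with $V_L^*$. For rational sections $\eta$ of $V_L\ten\omega$ and $\beta$ of $V_L^*\ten\omega$, we write $\langle\eta,\beta\rangle$ for the resulting quadratic differential on $C$. A point $x\in C''$, with image $\bar x\in C$, gives a linear form $\ev_x$ on the fibre of $V_L$ at $\bar x$.

\subsection{Principal parts}

Let $\Omega=\Omega^1_{K/\Cx}\ten_K\bar K$, and let $N$ be the pullback to $C$ of $\Omega^1_{X/\Cx}$. There is an exact sequence
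\begin{equation}\label{ext}
0\to\Omega\ten\cO\to N\to\omega\to0,
\end{equation}
whose class is the dual Kodaira--Spencer map $\H^0(C,\omega^2)\to\Omega$. By generic smoothness, the kernel $Q$ of this map has dimension $c$. Set $W=\H^0(C,\omega^2)/Q$, and fix a retraction $\Omega\to W$ defined over $K$.

For $L\ne\cO$, both $\H^0(L^{-1})$ and $\H^1(L^{-1}\ten\omega)$ vanish, while $\H^1(L^{-1})=E_L^*$. Hence the $L^{-1}$-component of $\H^1(C'',N)$ is the cokernel of the boundary map
$$
\theta\co E_{L^{-1}}\to\Hom(E_L,\Omega).
$$

We will compute with the following model for (\ref{ext}). Let $N_0$ be the bundle on $C$ whose local sections are quadratic differentials $m(y,u)$ in a variable $y\in C$, depending regularly on a parameter $u$, with at most a simple pole at $y=u$. Taking the polar part $\bar m(y)\,dy/(y-u)$ gives an exact sequence
$$
0\to\H^0(C,\omega^2)\ten\cO\to N_0\to\omega\to0.
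$$
Its class is the tensor defining Serre duality, up to a sign which we absorb in the Kodaira--Spencer map. The pushout of $N$ along $\Omega\to W$ is therefore $N_0/(Q\ten\cO)$.

\begin{definition}
Take $x\in C''(\bar K)$, a local parameter $w$ at $\bar x$, and $\alpha\in\Omega$. The class in $\H^1(C'',N)$ of the principal part $(dw+\alpha)/w$ at $x$ is called an \emph{elementary class} at $x$. Here $d$ is the differential over $\Cx$. For a differential $\eta$ on $C''$, we write $\eta(x)$ for $(\eta/dw)(x)$.
\end{definition}

\begin{lemma}\label{formula}
Let $L\neq\cO$. After projecting to $W$, we have $\theta(\beta)(\eta)=\pm\langle\eta,\beta\rangle$.

For each elementary class at $x$, there exists $q\in\H^0(C,\omega^2(\bar x))$, independent of $L$ and with polar part $dw^2/w$, such that the $L^{-1}$-component of the class is represented, after projecting to $W$, by
$$
\eta\mapsto\eta(x)q-\langle\eta,\beta\rangle.
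$$
Here $\beta$ is any section of $V_L^*\ten\omega(\bar x)$ with residue $\ev_x$.
\end{lemma}
\begin{proof}
Such a $\beta$ exists because $\H^1(V_L^*\ten\omega)=0$. Lift the image of $dw+\alpha$ to a local section $m$ of $N_0$, and set $q=m(-,\bar x)$. Choose a rational lift $\tilde\beta$ of $\beta$ to $L^{-1}\ten N_0$.

Subtract the principal parts of $\tilde\beta$ from the $L^{-1}$-component of $m/w$. This does not change the cohomology class, and the result takes values in $\H^0(C,\omega^2)\ten\cO$. To pair it with $\eta\in E_L$, we multiply by $\eta$ and sum the residues on $C''$.

The term $m/w$ contributes $\eta(x)q$. For general $y\in C$, the differential $u\mapsto\tilde\beta(y,u)\eta(u)$ has, besides the poles of $\tilde\beta$, simple poles at the points over $y$. Their residues sum to $-\langle\eta,\beta\rangle(y)$. By the residue theorem, the poles of $\tilde\beta$ contribute $\langle\eta,\beta\rangle$, giving the formula. The same calculation for regular $\beta$ computes $\theta$.
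\end{proof}

\begin{lemma}\label{elementary}
Every class in $\H^1(C'',N)$ can be written as $\sum_ia_i\delta_i$, where the $\delta_i$ are elementary classes at points $x_i$ with distinct images in $C$. The sum $\sum a_i$ is the image of the class in $\H^1(C'',\omega)=\bar K$.
\end{lemma}
\begin{proof}
Take $D=\sum x_i$, with distinct images in $C$, so large that $N(D)$ is globally generated and $\H^1(N(D))=0$. Any class is then represented by simple principal parts along $D$. After adding a general section of $N(D)$, their images in $\omega$ all have non-zero residues $a_i$, so they are multiples of elementary classes.
\end{proof}

\section{Weights}\label{weights}

\subsection{Purity}

We use the following facts about a smooth complex variety $T$ (\cite{Del}, \cite{PS}). There is a bigrading $\H^*(T,\Cx)=\bigoplus I^{p,q}$, compatible with pullbacks and cup products, which splits the Hodge and weight filtrations. Divisor classes lie in $I^{1,1}$. On $\H^2$ we have $p,q\le2\le p+q$, and complex conjugation exchanges the $(p,q)$ and $(q,p)$ pieces of the weight-graded space. The space $F^j\H^j(T,\Cx)$ consists of the global logarithmic $j$-forms. Finally, there are multiplicative maps $F^j\H^{2j}(T,\Cx)\to\H^j(T,\Omega^j_T)$ to algebraic Hodge cohomology, preserving cycle classes.

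The group $G$ acts on $Y$ after a finite \'etale base change $B'\to B$. We write $\sigma_L$ for the $L$-component of the pullback of $\sigma$ to $Y_{B'}$.

\begin{proposition}\label{pure}
If $L$ is good, then $\sigma_L\in I^{1,1}$.
\end{proposition}
\begin{proof}
Let $\nu$ be the part of $\sigma_L$ in $\bigoplus_qI^{2,q}$, so $\nu$ is a $2$-form. The right-hand side of (\ref{mc}) has no component with $p=4$. Taking isotypic components for $G\by G$, we see that the form $p_1^*\nu\wedge p_2^*\nu$ is zero.

Restrict $\nu$ to a section of $L\ten\bigwedge^2N$ on $C'$, and consider the sequence
$$
0\to{\textstyle\bigwedge^2}\Omega\ten L\to L\ten{\textstyle\bigwedge^2}N\to\Omega\ten L\ten\omega\to0.
$$
Since $\H^0(L)=0$, the form $\nu$ is determined by its image $\sum\alpha_j\ten\eta_j\in\Omega\ten E_L$, where we take the $\eta_j$ linearly independent. Vanishing of $p_1^*\nu\wedge p_2^*\nu$ gives $\alpha_i\wedge\alpha_j=0$ for all $i,j$, so this image is a pure tensor $\alpha\ten\eta$. It is killed by the boundary map, so $\alpha\wedge\theta(\eta)=0$.

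If $\nu\ne0$, it follows that $\theta(\eta)\in\Hom(E_{L^{-1}},\Omega)$ has rank at most $1$. However, (\ref{span}) allows us to prescribe the values of $\beta\in E_{L^{-1}}$ at $c+2$ points where $\eta\neq0$. Thus $\beta\mapsto\langle\eta,\beta\rangle$ has rank at least $c+2$, and $\theta(\eta)$ has rank at least $2$ by Lemma \ref{formula}. Therefore $\nu=0$.

This leaves components of types $(1,1)$, $(0,2)$ and $(1,2)$. The conjugate $\bar\sigma$ also satisfies (\ref{mc}), and $L^{-1}$ is good, so the same argument applies to $\overline{\sigma_L}=\bar\sigma_{L^{-1}}$. Looking first in weight $3$ and then in weight $2$, we find that the components of types $(1,2)$ and $(0,2)$ vanish.
\end{proof}

\subsection{The infinitesimal equation}

\begin{definition}\label{delta}
Let $\delta\in\H^1(C'',N)$ be the image of the $I^{1,1}$-component of $\sigma$. This is defined over $K$, and has degree $1$. Using Lemma \ref{elementary}, write
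$$
\delta=\sum_ia_i\delta_i,\qquad\sum_ia_i=1.
$$
Lemma \ref{formula} attaches to $\delta_i$ a point $x_i$ and a quadratic differential $q_i$. For good $L$ and $L'$, it also gives maps on $E_L$ and $E_{L'}$,
$$
\phi_i(\eta)=\eta(x_i)q_i-\langle\eta,\beta_i\rangle,\qquad\phi_i'(\eta')=\eta'(x_i)q_i-\langle\eta',\beta_i'\rangle,
$$
with values in $\H^0(C,\omega^2)$. Set $\phi=\sum a_i\phi_i$ and $\phi'=\sum a_i\phi_i'$.
\end{definition}

\begin{proposition}\label{inf}
For good $L$ and $L'$, the bilinear map
$$
E_L\by E_{L'}\to{\textstyle\bigwedge^2}W,\qquad(\eta,\eta')\mapsto\phi(\eta)\wedge\phi'(\eta')-\sum_ia_i\,\phi_i(\eta)\wedge\phi_i'(\eta')
$$
is a sum of maps of the forms $\langle\eta,\beta\rangle\wedge\psi'(\eta')$ and $\psi(\eta)\wedge\langle\eta',\beta'\rangle$, where $\beta\in E_{L^{-1}}$, $\beta'\in E_{L'^{-1}}$, and $\psi,\psi'$ are linear maps to $W$.
\end{proposition}
\begin{proof}
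Take the $(L^{-1},L'^{-1})$-component of (\ref{mc}), and then its part of type $(2,2)$. By Proposition \ref{pure}, this has the effect of replacing $\sigma$ on both sides by its $I^{1,1}$-component. Passing to Hodge cohomology, we see that
\begin{equation}\label{hodgemc}
p_1^*\delta\cup p_2^*\delta-[\Delta]\cup p_1^*\delta\quad\in\H^2(C''\by_{\bar K}C'',\Omega^2_{/\Cx})
\end{equation}
has zero $(L^{-1},L'^{-1})$-component.

An elementary class satisfies $[\Delta]\cup p_1^*\delta_i=p_1^*\delta_i\cup p_2^*\delta_i$. Indeed, both sides are supported at $(x_i,x_i)$, where the identity reads
$$
\frac{dw_1+\alpha}{w_1}\cup\frac{dw_2-dw_1}{w_2-w_1}=\frac{dw_1+\alpha}{w_1}\cup\frac{dw_2+\alpha}{w_2}.
$$
This holds in local cohomology, since the numerators have the same wedge product and the two systems of parameters differ by a matrix of determinant $1$. Thus (\ref{hodgemc}) equals $p_1^*\delta\cup p_2^*\delta-\sum a_i\,p_1^*\delta_i\cup p_2^*\delta_i$.

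The sheaf $\Omega^2_{/\Cx}$ has a filtration with quotients
$$
{\textstyle\bigwedge^2}\Omega\ten\cO,\qquad\Omega\ten(p_1^*\omega\oplus p_2^*\omega),\qquad p_1^*\omega\ten p_2^*\omega.
$$
Since $L$ and $L'$ are non-trivial, the K\"unneth formula shows that the $(L^{-1},L'^{-1})$-components of their cohomology are concentrated in degrees $2$, $1$ and $0$ respectively. The component of $\H^2(\Omega^2_{/\Cx})$ is therefore the quotient of $\bigwedge^2\Omega\ten E_L^*\ten E_{L'}^*$ by the terms $\theta(\beta)\wedge\psi'$ and $\psi\wedge\theta(\beta')$. External products are given by wedge products of representatives, up to a fixed sign. Projecting to $W$ and applying Lemma \ref{formula} completes the proof.
\end{proof}

\section{Solving the Maurer--Cartan equation}\label{solve}

\subsection{Schiffer variations}

Let $F$ be the function field of $(X_K)^{c+1}$, and extend scalars from $\bar K$ to an algebraic closure $\bar F$. On $C$, we then have tautological points $z_0,\ldots,z_c$, which are independent and generic over $\bar K$. In particular, they are distinct from the $\bar x_i$. Set $Z=z_0+\cdots+z_c$.

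Evaluation at any $c$ of these points is an isomorphism on $Q$. There is thus a linear form
$$
t(q)=\sum_{j=0}^ct_j\,q(z_j)
$$
on quadratic differentials regular along $Z$, defined over $F$, which kills $Q$ and has all $t_j\ne0$. It gives a morphism $N\to N_0/(Q\ten\cO)\to\cO(Z)$, by $m\mapsto t(m(-,u))$.

\begin{definition}
Let $e\in\H^1(C'',\cO(Z))=\H^0(C'',\omega(-Z))^*$ be the image of $\delta$. Explicitly,
$$
e(\eta)=\sum_ib_i\,\eta(x_i),\qquad b_i=a_i\,t(q_i).
$$
Write $e_L$ for the restriction of $e$ to $E_L(-Z)$, and $U_L$ for the kernel of $e_L$.
\end{definition}

Note that $e$ is defined over $F$, and does not depend on how $\delta$ was written as a sum of elementary classes.

\begin{lemma}\label{nonzero}
The form $e_{\cO}$ is non-zero.
\end{lemma}
\begin{proof}
We show that $e$ is non-zero on $\H^0(C,\omega(-Z))$. Let $Z_1=z_1+\cdots+z_c$. The bundle $\omega(-Z_1)$ has no base points. This is clear if $c=0$. Otherwise, a base point for general $Z_1$ would give $\dim W^1_{c+1}(C)\ge c-1$, and Martens' theorem (\cite{ACGH} IV.5) would imply that $C$ is hyperelliptic. But the hyperelliptic locus has codimension $g-2>c$.

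Adding elements of $Q$ to the $q_i$ does not change $t(q_i)$, so we may assume that the $q_i$ vanish on $Z_1$. This modification does not involve $z_0$. For $\zeta\in\H^0(C,\omega(-Z_1))$, set
$$
\Phi(\zeta)=\sum_ia_i\,\zeta(\bar x_i)\,q_i.
$$
If $\zeta(z_0)=0$, then $e(\zeta)=t_0\Phi(\zeta)(z_0)$. Suppose that this always vanishes. Since $z_0$ is generic, it follows that $\Phi(\zeta)\zeta'=\Phi(\zeta')\zeta$ for all $\zeta,\zeta'$, so $\Phi(\zeta)=\zeta\beta$ for a fixed rational differential $\beta$.

Now, $\Phi(\zeta)$ vanishes on $Z_1$, and the sections $\zeta$ generate $\omega(-Z_1)$. The only poles of $\beta$ are therefore simple poles at the $\bar x_i$, with residues $a_i$. This contradicts $\sum a_i=1$.
\end{proof}

\begin{lemma}\label{hyper}
Let $L$ be good.
\begin{enumerate}
\item The map $U_L\to(V_L\ten\omega)|_D$ is surjective for general $D$ of degree $c+2$.
\item The subsheaf $\cU_L\subset V_L\ten\omega(-Z)$ generated by $U_L$ has colength at most $1$. If the colength is $1$, with the quotient supported at $u$, then $e_L(\eta)=\varepsilon_L(\eta(u))$ for a non-zero linear form $\varepsilon_L$ on the fibre at $u$.
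\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item By (\ref{span}) and (\ref{bound}), $E_L(-Z)$ surjects onto the fibres over a general divisor of degree $c+3\le g-2-c$. If the statement fails, then $e_L$ is non-zero and factors through restriction to a general divisor of degree $c+2$. Let $j\ge1$ be the least degree for which it so factors. Then it factors through both $D_0+y$ and $D_0+y'$, for general $y,y'$ and general $D_0$ of degree $j-1$. Surjectivity over $D_0+y+y'$ shows that it factors through $D_0$, a contradiction.

\item Let $\mathcal{T}$ be the quotient sheaf. Since $c+3\le g-2$, the map $E_L(-Z)\to\mathcal{T}|_D$ is surjective for every $D$ of degree $2$. It kills $U_L$, so $\mathcal{T}|_D$ always has length at most $1$, and hence so does $\mathcal{T}$. If $\mathcal{T}\neq0$, then $E_L(-Z)\to\mathcal{T}$ is a non-zero linear form killing $U_L$, so is proportional to $e_L$.\qedhere
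\end{enumerate}
\end{proof}

When the colength is $1$, we call $u$ the \emph{base point} of $e_L$.

\subsection{The residue identity}

Since $\pi$ is Galois, we have
\begin{equation}\label{decomp}
V_L\ten V_{L'}=\bigoplus_{\gamma\in\Gal(C'/C)}V_{L\ten\gamma^*L'}.
\end{equation}
Write $\zeta\mapsto\zeta^\Delta$ for projection to the summand $V_{L\ten L'}$, which is given by multiplication of functions.

\begin{proposition}\label{residue}
Let $L$ and $L'$ be good, with $e_{L\ten L'}\ne0$. Then $e_L$ and $e_{L'}$ have a common base point $u$. Moreover, trivialising $\omega$ and $\cO(Z)$ at $u$, there is a constant $\lambda\ne0$ such that
$$
e(\zeta^\Delta)=\lambda\,(\varepsilon_L\ten\varepsilon_{L'})(\zeta(u))
$$
for all $\zeta\in\H^0(C,V_L\ten V_{L'}\ten\omega(-Z))$.
\end{proposition}
\begin{proof}
Write $U=U_L$ and $U'=U_{L'}$. We contract the identity of Proposition \ref{inf} with $t\in W^*$, and evaluate on $\eta\in U$, $\eta'\in U'$. These sections vanish on $Z$, so $t\langle\eta,\beta\rangle=0$ whenever $\beta$ is regular along $Z$, and similarly for $\eta'$. Thus $t(\phi_i(\eta))=t(q_i)\eta(x_i)$, and $t(\phi(\eta))=e(\eta)=0$. Likewise $t(\phi'(\eta'))=0$, so the term $\phi\wedge\phi'$ contributes nothing.

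The term $\phi_i\wedge\phi_i'$ contracts to
$$
t(q_i)\bigl(\eta(x_i)\phi_i'(\eta')-\eta'(x_i)\phi_i(\eta)\bigr)=t(q_i)\bigl(\eta'(x_i)\langle\eta,\beta_i\rangle-\eta(x_i)\langle\eta',\beta_i'\rangle\bigr),
$$
the multiples of $q_i$ having cancelled. The remaining terms have the form $\langle\eta,A(\eta')\rangle$ or $\langle\eta',A'(\eta)\rangle$, for linear maps $A\co U'\to E_{L^{-1}}$ and $A'\co U\to E_{L'^{-1}}$. We may therefore choose $A$ and $A'$ so that, setting
$$
R(\eta')=A(\eta')+\sum_ib_i\,\eta'(x_i)\beta_i,\qquad R'(\eta)=A'(\eta)+\sum_ib_i\,\eta(x_i)\beta_i',
$$
the bilinear map
$$
\Psi(\eta,\eta')=\langle\eta,R(\eta')\rangle-\langle\eta',R'(\eta)\rangle
$$
takes values in $Q$.

We claim that $\Psi=0$. Take $D$ general of degree $j\le c$. We show that $\Psi$ vanishes on $U(-D)\by U'(-D)$, by descending induction on $j$. For $j=c$, this holds because no non-zero element of $Q$ vanishes on $D$. For $j<c$, take general points $y_1,y_2,y_3$. By Lemma \ref{hyper}(1), for $a\ne b$ we have
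$$
U'(-D)=U'(-D-y_a)+U'(-D-y_b),
$$
so the inductive hypothesis shows that $\Psi$ vanishes on $U(-D-y_a-y_b)\by U'(-D)$. By the same lemma, the three spaces $U(-D-y_a-y_b)$ span $U(-D)$. This proves the claim.

Now, $U$ and $U'$ span the generic fibres of $V_L\ten\omega$ and $V_{L'}\ten\omega$. The common value $\langle\eta,R(\eta')\rangle=\langle\eta',R'(\eta)\rangle$ is linear over $\bar F(C)$ in $\eta$ by the first expression, and in $\eta'$ by the second. There is thus a rational section $\Theta$ of $V_L^*\ten V_{L'}^*$ with
$$
\Theta(-,\eta')=R(\eta'),\qquad\Theta(\eta,-)=R'(\eta).
$$

We next determine the poles of $\Theta$. Near a point $u\in C$, let $\Theta_0$ be a local section with principal part $b_i\,\ev_{x_i}\ten\ev_{x_i}/w$ if $u=\bar x_i$, and let $\Theta_0=0$ otherwise. The formulae for $R$ and $R'$ show that $\Theta-\Theta_0$ is regular when paired with any section of $\cU_L$, or with any section of $\cU_{L'}$. By Lemma \ref{hyper}(2), it is therefore a regular section of $V_L^*\ten V_{L'}^*(Z)$ at $u$, unless $u$ is a base point of both $e_L$ and $e_{L'}$. In that case it has at most a simple pole as a section of this bundle. The polar part then kills $\ker\varepsilon_L$ and $\ker\varepsilon_{L'}$, so is a multiple of $\varepsilon_L\ten\varepsilon_{L'}$.

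Finally, we apply the residue theorem to the differential $\Theta(\zeta)$. The terms $\Theta_0$ contribute $\sum b_i\zeta^\Delta(x_i)=e(\zeta^\Delta)$. The only other possible contribution is a fixed multiple of $(\varepsilon_L\ten\varepsilon_{L'})(\zeta(u))$, at a common base point $u$. Since $e_{L\ten L'}\neq0$ and $\zeta\mapsto\zeta^\Delta$ is surjective, this contribution must be present and non-zero.
\end{proof}

\begin{corollary}\label{point}
If $(L,L')$ is compatible, then there is a point $x\in C'(\bar F)$ such that $e_L$ and $e_{L'}$ are both non-zero multiples of evaluation at $x$. This point is determined by $e_L$, and also by $e_{L'}$.
\end{corollary}
\begin{proof}
For any good $M$, Lemma \ref{nonzero} allows us to apply Proposition \ref{residue} to the pair $(M,M^{-1})$. Thus $e_M$ has a base point, and in particular $e_M\ne0$. Taking $M=L\ten L'$, we see that the proposition also applies to $(L,L')$.

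Let $u$ be the common base point. The forms $\varepsilon_L$ and $\varepsilon_{L'}$ have components $\varepsilon_v$ and $\varepsilon'_v$ indexed by $v\in\pi^{-1}(u)$. If $\zeta$ lies in a summand of (\ref{decomp}) with $\gamma\ne1$, then $\zeta^\Delta=0$. As $L\ten\gamma^*L'$ is good, such sections span the fibre of that summand at $u$. Therefore $\varepsilon_v\varepsilon'_{v'}=0$ whenever $v\ne v'$. Both forms are non-zero, so they are supported at one and the same point $x$.

For uniqueness, note that $E_L(-Z)$ surjects onto the fibres over any two points of $C$, so evaluations at distinct points of $C'$ are linearly independent. The same holds for $L'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Take $L_0,L_0'$ from Lemma \ref{choose}, and let $x'\in C'(\bar F)$ be the point given by Corollary \ref{point}. Since $e$ is defined over $F$, any $\tau\in\Gal(\bar F/F)$ carries $e_{L_0}$ to $e_{\tau L_0}$, which is thus a multiple of evaluation at $\tau x'$. But $(\tau L_0,L_0')$ is compatible, so $\tau x'$ is the point determined by $e_{L_0'}$, namely $x'$.

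Hence $x'\in X'(F)$, so it is a rational map from $(X_K)^{c+1}$ to $X'_K$. As $g'>g$, this map is constant in each variable. Therefore $x'\in X'(K)$.

If $y\in X'(B)$ induces $s$, lift it to a point $\tilde y\in Y(B)$ inducing $s$. By Lemma \ref{cycle}, $\sigma$ is the class of $\tilde y(B)$, so $\delta$ is the elementary class $dw/w$ at $\tilde y$. Then $e_{L_0}$ is a multiple of evaluation at $y$, so $y=x'$.
\end{proof}

\section{The section conjecture}\label{conj}

\subsection{Complex families}

\begin{theorem}\label{geom}
Let $B$ be a smooth connected complex variety, and $X\to B$ a smooth proper family of connected curves of genus $g\ge2$. Assume that the image of $B$ in $\cM_g$ has dimension at least $(5g-1)/2$. Then every splitting of $\pi_1(X)\to\pi_1(B)$ is induced by a unique point of $X(B)$.
\end{theorem}
\begin{proof}
The hypothesis is equivalent to (\ref{bound}). Let $s$ be a splitting, and $X'$ a neighbourhood of degree at least $g$. Since $B$ is smooth and the fibres of $X'$ contain no rational curves, rational sections extend, giving $X'(B)=X'(\Cx(B))$. This set is non-empty by Proposition \ref{main}.

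By the theorem of Manin and Grauert (\cite{Man}, \cite{Gra}), a non-isotrivial curve of genus at least $2$ over a complex function field has only finitely many points. Thus $X(B)$ is finite, and hence so is $X'(B)$. Lemma \ref{limit} now shows that $s$ is induced by a point.

Any two points inducing $s$ lift to points of $X'(B)$ inducing $s$, and these are equal by Proposition \ref{main}.
\end{proof}

\begin{corollary}\label{birman}
For $g\ge5$, the profinite Birman sequence
$$
1\to\Pi\to\widehat{\Mod}_{g,1}\to\widehat{\Mod}_g\to1
$$
does not split over any open subgroup of $\widehat{\Mod}_g$.
\end{corollary}
\begin{proof}
We may assume that the subgroup lies in the subgroup of level $3$, so it is $\pi_1(B)$ for a smooth variety $B$, finite and \'etale over the stack $\cM_g$. By Theorem \ref{geom}, a splitting gives a section of the universal curve over $B$. This pulls back to a holomorphic section over Teichm\"uller space, and Hubbard (\cite{Hub}) proved that there are none for $g\ge3$.
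\end{proof}

\subsection{Finitely generated fields}

Let $K$ be finitely generated over $\Q$, and let $k$ be the algebraic closure of $\Q$ in $K$. Any smooth proper geometrically connected curve over $K$ of genus at least $2$ extends to a smooth proper family $X\to B$, with $B$ a smooth geometrically connected $k$-variety with function field $K$. The following weight argument is well known (compare \cite{Stix}).

\begin{lemma}\label{unram}
Every splitting $s$ of $\pi_1(X_K)\to\Gal(\bar K/K)$ is the pullback of a splitting of $\pi_1(X)\to\pi_1(B)$.
\end{lemma}
\begin{proof}
The group $\pi_1(X_K)$ is the fibre product of $\pi_1(X)$ and $\Gal(\bar K/K)$ over $\pi_1(B)$. By Zariski--Nagata purity, it thus suffices to show that the map $\bar s\co\Gal(\bar K/K)\to\pi_1(X)$ kills the inertia group $I_v\cong\hat\Z(1)$ of each prime divisor $v$ of $B$. Note that $\bar s(I_v)\le\Pi$.

If $\bar s(I_v)\ne1$, choose an open characteristic subgroup $\Pi'$ not containing it, and set $H=\Pi'\cdot\bar s(I_v)$. Since $H/\Pi'$ is cyclic, the map $I_v\to H^{\ab}$ is non-zero. It is equivariant for the decomposition group $D_v$, acting on $H$ by conjugation through $s$.

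The group $H\cdot s(D_v)$ defines a curve over the Henselisation of $K$ at $v$, whose Jacobian has Tate module $H^{\ab}$. Inertia acts on $H$ by inner automorphisms, so trivially on $H^{\ab}$. By the N\'eron--Ogg--Shafarevich criterion, this Jacobian reduces to an abelian variety $J$ over the residue field of $v$, which is finitely generated. For some $\ell$, we obtain a non-zero Galois-equivariant map $\Z_\ell(1)\to T_\ell J$. This is impossible, since specialisation to a finite field shows that the two sides have weights $-2$ and $-1$.
\end{proof}

\begin{theorem}\label{arith}
Let $K$ be a finitely generated field of characteristic zero, and $X_K$ a smooth proper geometrically connected curve over $K$, of genus $g\ge2$, with $\mu(X_K)\ge(5g-1)/2$. Then $X_K(K)$ is in bijection with the set of $\pi_1(X_{\bar K})$-conjugacy classes of splittings of
$$
1\to\pi_1(X_{\bar K})\to\pi_1(X_K)\to\Gal(\bar K/K)\to1.
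$$
\end{theorem}
\begin{proof}
Extend $X_K$ to $X\to B$ as above, and embed $k$ in $\Cx$. The image of $B_\Cx$ in $\cM_g$ has dimension $\mu(X_K)$, so Theorem \ref{geom} applies to $X_\Cx\to B_\Cx$. Since $X(K)=X(B)\subset X(B_\Cx)$, the uniqueness statement in that theorem gives injectivity.

For surjectivity, Lemma \ref{unram} allows us to start with a splitting $s$ of $\pi_1(X)\to\pi_1(B)$. Write $s_\Cx$ for its restriction to $\pi_1(B_\Cx)=\pi_1(B_{\bar k})$, and let $X'\to X$ be a neighbourhood of $s$ of degree at least $g$. By Theorem \ref{geom}, there is a point $y\in X'(B_\Cx)$ inducing $s_\Cx$, and by Proposition \ref{main} it is unique.

An automorphism of $\Cx$ over $k$ acts on the geometric fundamental groups of $X'$ and $B$ through conjugation by an element of $\pi_1(X')$, which we may take to lie in $s(\pi_1B)$. It therefore preserves the conjugacy class of $s_\Cx$, and hence fixes $y$. Thus $y$ is defined over $k$, so $X'(B)$ is non-empty. It is finite, being contained in $X'(B_\Cx)$. By Lemma \ref{limit}, $s$ is induced by a point of $X(B)$, as required.
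\end{proof}

\begin{corollary}
For $g\ge5$, the section conjecture holds for the generic curve of genus $g$ over every finitely generated extension of $\Q(\cM_g)$.
\end{corollary}

\end{document}
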